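\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shU}{\mathcal{U}}
\newcommand{\shX}{\mathcal{X}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Split reduction]{Split reduction for forms of small degree}
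\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11D72, 14G20, 12E30, 14E18}

\begin{abstract}
Using jets with Witt vector coefficients, we extend Colliot-Th\'el\`ene's
theorem on special fibers of hypersurfaces of small degree to positive and mixed
characteristic, with a sharp bound for imperfect residue fields. This determines the
Diophantine dimension of complete discretely valued fields with
pseudo-algebraically closed residue field of characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A field is called $C_i$ if each form of degree $d$ in more than $d^i$ variables has a nontrivial zero.
By the work of Lang \cite{Lang 1952} and Greenberg \cite{Greenberg 1966}, the field $k((t))$ is $C_{i+1}$
whenever $k$ is $C_i$. In mixed characteristic this principle breaks down: Terjanian \cite{Terjanian 1966}
found an anisotropic quartic form in eighteen variables over $\QQ_2$. It remains valid for algebraically
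closed residue fields \cite{Lang 1952}, and for $p$-adic fields when $p$ is large in terms of the degree
\cite{Ax; Kochen 1965}. Do hypersurfaces really degenerate in a worse way in mixed characteristic,
or is the failure due only to a lack of rational points on geometrically integral varieties over the residue field?
We shall see that for $d^2\leq n$ the second explanation is the right one, whatever the perfect residue field.

Following Skorobogatov \cite{Skorobogatov 1996}, one calls a scheme of finite type over a field \emph{split}
if it contains a nonempty geometrically integral open subscheme.
Colliot-Th\'el\`ene proved that if the residue field $k$ of a discrete valuation ring has characteristic zero,
then a regular normal crossing model of a smooth hypersurface of degree $d$ in $\PP^n$, $d^2\leq n$, has split special fiber
(\cite{CT 2008}; see also \cite{CT 2011}, Th\'eor\`eme 12.3).
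He enlarges $k$ to a \emph{PAC field}, that is, a field over which all geometrically integral varieties have rational points,
and combines Greenberg's theorem with Koll\'ar's result \cite{Kollar 2007} that PAC fields of characteristic zero are $C_1$.
By results of Fried and Jarden (\cite{Fried; Jarden 2008}, Section 21.3), this approach also covers
equal characteristic $p$ if $k$ is perfect and contains $\overline{\FF}_p$.
It needs a coefficient field, and says nothing in mixed characteristic.
The recent transfer theorem for the $C_i$ property of Gambardella and Kartas \cite{Gambardella; Kartas 2026} likewise concerns
equal characteristic. Our first result removes all restrictions on the characteristic, and allows imperfect residue fields:

\begin{maintheorem}
Let $R$ be a discrete valuation ring whose residue field $k$ has characteristic $p>0$,
and suppose $[k:k^p]\leq p^r$ with $r\geq 1$. Let $\shX$ be a regular proper flat $R$-scheme whose generic fiber is defined in $\PP^n$
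by forms of degrees $d_1,\ldots,d_m$ with $\sum d_\mu^{r+1}\leq n$. Then the special fiber of $\shX$ is split.
\end{maintheorem}

So the condition $d^2\leq n$ suffices for all perfect residue fields, and even for fields like $\FF_q(t)$.
Since regular models are not known to exist, it is better to have a statement that does not mention them.
We call an extension of discrete valuation rings \emph{admissible} if it preserves uniformizers and
its residue field extension is regular. The main result of the paper makes no assumption on singularities:

\begin{maintheorem}
Let $R$ and $r$ be as above. Then forms over $R$ of degrees $d_1,\ldots,d_m$ in more than $\sum d_\mu^{r+1}$ variables
have a nontrivial common zero in some admissible extension of $R$.
\end{maintheorem}

With $r$ chosen minimal, this bound is sharp for every $R$ whose residue field is not algebraically closed.
Over PAC residue fields one obtains zeros in the ground field:

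\begin{maintheorem}
Let $K$ be a complete discretely valued field whose residue field $k$ is a PAC field of characteristic $p>0$,
and let $r\geq 1$. Then $K$ is $C_{r+1}$ if and only if $[k:k^p]\leq p^r$.
\end{maintheorem}

In particular, the fraction field of the ring of Witt vectors over any perfect PAC field is $C_2$.
The relation to conjectures of Ax and of Kato and Kuzumaki is explained in Remark \ref{special cases}.

The difficulty is to find a valuation with value group generated by the uniformizer that is fixed by an arbitrary Galois group.
In characteristic zero, Koll\'ar \cite{Kollar 2007} and Hogadi and Xu \cite{Hogadi; Xu 2009} obtain Galois-invariant
subvarieties from the birational geometry of pairs. We use spaces of jets instead. Their asymptotic codimension takes the place of a log canonical threshold,
as in Musta\c{t}\u{a}'s formula \cite{Mustata 2002}, and is estimated by counting Witt components, as in \cite{Lang 1952}.
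Letting two points on a line collide, a device known from the factorization structure on jet schemes \cite{Beilinson; Drinfeld 2004},
we show that the families of jets of almost minimal codimension form a directed set. Its limit involves no choice that
the Galois group could move. The jet variable also serves as Taylor variable for one element of a $p$-basis,
which is why the first degree of imperfection comes for free.

Section \ref{recollections} collects facts on field extensions and Witt vectors.
In Section \ref{notion} we define weakly $C_i$ rings and establish their permanence properties.
Section \ref{cones} contains the two dimension estimates for jets, and
Section \ref{valuation} turns them into an invariant valuation.
The main result is deduced in Section \ref{arbitrary}, and the other two theorems in Section \ref{applications}.

\section{Regular extensions and Witt vectors}
\label{recollections}

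Throughout, $p$ is a fixed prime number. A \emph{system} over a ring is a family $f=(f_1,\ldots,f_m)$, $m\geq 1$, of forms
of degrees $d_1,\ldots,d_m\geq 1$ in variables $X=(X_1,\ldots,X_N)$. The zero polynomial counts as a form of any degree.
A vector over a local ring is \emph{primitive} if one of its entries is a unit.
Extensions of discrete valuation rings are understood to be local.

A field extension $k\subset k'$ is \emph{regular} if $k'\otimes_kl$ is a field for each finite extension $k\subset l$.
Equivalently, it is separable and $k$ is algebraically closed in $k'$. Regularity is transitive.
If $k\subset k'$ is regular and $k\subset k_1$ is arbitrary, then $k'\otimes_kk_1$ is a domain whose fraction field is regular over $k_1$.
In characteristic $p$, an extension $k\subset k'$ is separable if and only if a $p$-basis of $k$ remains $p$-independent in $k'$.
For all this, see \cite{Fried; Jarden 2008}, Sections 2.6 and 2.7.

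Let $B$ be a local ring, not necessarily noetherian, whose maximal ideal is generated by a nonzerodivisor $\pi$. Then
$$
B^\natural=B\Big/\bigcap_{n\geq 0}\pi^nB
$$
is a discrete valuation ring with uniformizer $\pi$ and the same residue field. Indeed, the powers of $\pi$ are nonzero in $B^\natural$,
and each nonzero element is a unit times such a power.
This applies to an ultraproduct $B=\prod_\shU R_\alpha$ of discrete valuation rings, whose residue field is the ultraproduct
of the residue fields. When an ultrafilter $\shU$ is given, ``almost all'' refers to it.

In order to treat mixed and equal characteristic together, we let $\Lambda$ denote one of the following two
functors on perfect $\FF_p$-algebras:
$$
\Lambda(A)=W(A)\text{ with }\pi=p,\qquad\text{or}\qquad\Lambda(A)=A[[\pi]].
$$
In both cases $\pi$ is a nonzerodivisor, the projection $\Lambda(A)\ra\Lambda(A)/\pi=A$ has a multiplicative section $z\mapsto[z]$,
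and each element has a unique expansion $\sum[z_i]\pi^i$ (\cite{Serre 1979}, Chapter II). Hence
$\pi^n\Lambda(A')\cap\Lambda(A)=\pi^n\Lambda(A)$ for perfect rings $A\subset A'$.
We identify $\Lambda(A)/\pi^b$ with $A^b$, taking as \emph{coordinates} the Witt components $z_i^{p^i}$ in the first case
and the $z_i$ in the second. The ring operations are then given by polynomials over $\FF_p$,
and the multiples of $\pi^a$ are defined by the vanishing of the first $a$ coordinates.
Multiplication by $[z]$ multiplies each coordinate by a positive power of $z$.

Finally, we need the reduction of varieties. Let $\Omega$ be an algebraically closed field, $L$ an algebraic closure of $\Omega((u))$,
and $V\subset L$ its valuation ring, which has residue field $\Omega$.

\begin{lemma}
\label{reduction}
Let $Y\subset L^n$ be an irreducible closed subset containing the origin. Then the image $\overline{Y}\subset\Omega^n$ of $Y\cap V^n$
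is closed, and its irreducible components have the same dimension as $Y$.
\end{lemma}

\proof
The variety $Y$ is defined over a finite extension of $\Omega((u))$, with valuation ring $V_0$.
Its closure in affine space over $V_0$ is integral and flat, with nonempty special fiber.
This fiber is thus equidimensional of dimension $\dim(Y)$.
Each of its closed points is a specialization of a closed point of the generic fiber
(\cite{Liu 2002}, Section 10.1), hence lifts to a $V$-valued point because $V_0$ is henselian.
\qed

\section{Weakly $C_i$ rings}
\label{notion}

The following notion is modeled on the weakly $C_i$ fields of \cite{Fried; Jarden 2008}, Chapter 21.

\begin{definition}
An extension $R\subset R'$ of discrete valuation rings is \emph{admissible} if a uniformizer of $R$ is a uniformizer of $R'$,
and the residue field extension $k\subset k'$ is regular.
We say that $R$ is \emph{weakly $C_i$} if each system over $R$ with $N>\sum d_\mu^i$ has a primitive zero in some admissible extension.
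\end{definition}

Admissibility is transitive. Examples of admissible extensions are the completion $\widehat{R}$ and the Gauss extension $R[T]_{(\pi)}$,
where $\pi\in R$ is a uniformizer.

\begin{lemma}
\label{base change}
Let $R\subset R'$ be admissible, and $R\subset R_1$ be any extension of discrete valuation rings.
Then there is an admissible extension $R_1\subset R_1'$ and a homomorphism of $R$-algebras $R'\ra R_1'$.
If $R_1$ is finite over $R$, one may take $R_1'=R'\otimes_RR_1$.
\end{lemma}

\proof
Let $\pi_1\in R_1$ be a uniformizer and $k_1$ the residue field. The ring $B=R'\otimes_RR_1$ is flat over $R_1$, and
$B/\pi_1B=k'\otimes_kk_1$ is a domain with fraction field regular over $k_1$. So $R_1'=(B_{(\pi_1)})^\natural$ has the required properties.
If $R_1$ is finite over $R$, then $B$ is finite over $R'$. It is therefore noetherian, and its maximal ideals contain $\pi_1$.
Since $B/\pi_1B$ is now a field, $B$ is already a discrete valuation ring.
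\qed

\medskip
The transition theorems of Lang \cite{Lang 1952} and Nagata \cite{Nagata 1957} carry over to our setting:

\begin{proposition}
\label{permanence}
Let $R$ be a discrete valuation ring with uniformizer $\pi$.
\begin{enumerate}
\item If an admissible extension of $R$ is weakly $C_i$, so is $R$.
\item If $R$ is weakly $C_i$, so is every extension $R_1$ with finite residue degree.
\item If $R$ is a filtered union of weakly $C_i$ rings that it dominates, then $R$ is weakly $C_i$.
\item If $R$ is weakly $C_i$, then $R[T]_{(\pi)}$ is weakly $C_{i+1}$.
\end{enumerate}
\end{proposition}

\proof
Assertion (i) follows from transitivity, and (iii) from Lemma \ref{base change}.

For (ii), consider first $R_1=\widehat{R}$. Let $f$ be a system over $\widehat{R}$ with $N>\sum d_\mu^i$.
For each $c\geq 1$, choose a system over $R$ of the same degrees that is congruent to $f$ modulo $\pi^c$,
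and a primitive zero $x_c$ of it in an admissible extension $R_c$. After completing, we have $\widehat{R}\subset R_c$.
For a nonprincipal ultrafilter $\shU$, the $x_c$ define a primitive zero of $f$ in $(\prod_\shU R_c)^\natural$.
This ring is admissible over $\widehat{R}$, because
$(\prod_\shU k_c)\otimes_kl=\prod_\shU(k_c\otimes_kl)$ is a field for each finite extension $k\subset l$.

In view of (i), we may now assume that $R$ and $R_1$ are complete. Then $R_1$ is a free $R$-module of finite rank $n$.
Written in a basis, a system over $R_1$ becomes a system over $R$ in $nN$ variables, with $n$ forms of degree $d_\mu$ for each $\mu$.
The inequality is preserved. A primitive zero in an admissible extension $R'$ gives a nontrivial zero of the original system in $R'\otimes_RR_1$.
By Lemma \ref{base change} this ring is admissible over $R_1$, and we can rescale the zero to be primitive.

In (iv) we may assume that the coefficients are polynomials in $T$, say of degree at most $h$.
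Substitute polynomials of degree at most $n$ with unknown coefficients for the variables.
This yields a system over $R$ in $(n+1)N$ variables, with $d_\mu n+h+1$ forms of degree $d_\mu$ for each $\mu$.
If $N>\sum d_\mu^{i+1}$, then $(n+1)N>\sum(d_\mu n+h+1)d_\mu^i$ for large $n$.
We get a nontrivial zero in $R'[T]$ for some admissible $R\subset R'$, and $R'[T]_{(\pi)}$ is admissible over $R[T]_{(\pi)}$.
\qed

\section{Cones of jets}
\label{cones}

In this section and the next, $k_0$ is a perfect field of characteristic $p$, and
$$
R=\Lambda(k_0)[T]_{(\pi)}.
$$
Its residue field is $k=k_0(t)$, where $t$ is the class of $T$. Choose an algebraic closure $k\subset\Omega$ and put $s=T-[t]$, so that
$\Lambda(k_0)[T]\subset\Lambda(\Omega)[s]$.
We fix a system $f$ over $\Lambda(k_0)[T]$ with $N>\sum d_\mu^2$, together with an integer $c\geq 1$,
which will be the precision of an approximate zero. Set
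$$
a=1+c\sum d_\mu,\qquad b_\mu=ad_\mu+c,\qquad d=\max d_\mu,\qquad b=\max b_\mu.
$$
The assumption on $N$ enters only through the inequality
\begin{equation}
\label{count}
\sum b_\mu d_\mu=a\sum d_\mu^2+a-1\leq aN-1.
\end{equation}

For $j\geq 0$, consider the set of jets
$$
J_j=\bigl(\Lambda(\Omega)[s]/(\pi^b,s^{dj})\bigr)^N.
$$
The coordinates of the coefficients make it an affine space over $\Omega$ of dimension $bdjN$.
The group $\Omega^\times$ acts with positive weights via $x\mapsto[z]x$, and
the \emph{truncation maps} $J_{j'}\ra J_j$, $j'\geq j$, are coordinate projections. Let
$$
Z_j=\left\{x\in J_j\mid f_\mu(x)\equiv 0 \text{ modulo }(\pi^{b_\mu},s^{d_\mu j})\text{ for all }\mu\right\}.
$$
This is an $\Omega^\times$-stable closed subset that contains the origin and is defined by $j\sum b_\mu d_\mu$ equations.
By (\ref{count}), its codimension $\gamma_j=\dim(J_j)-\dim(Z_j)$ satisfies
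\begin{equation}
\label{krull}
\gamma_j\leq(aN-1)j.
\end{equation}

\begin{definition}
A \emph{cone of level $j$} is an $\Omega^\times$-stable irreducible closed subset $C\subset Z_j$. We write $\codim(C)$ for its codimension in $J_j$.
A cone $D$ of level at least $j$ \emph{refines} $C$ if truncation maps $D$ into $C$.
\end{definition}

Each cone contains the origin, and the irreducible components of $Z_j$ are cones.
The basic construction is as follows:

\begin{proposition}
\label{collision}
Let $C$ and $C'$ be cones of levels $j$ and $j'$. Then there is a cone $D$ of level $j+j'$ that refines both, with
$\codim(D)=\codim(C)+\codim(C')$.
\end{proposition}

\proof
We place $C$ and $C'$ at two different points of the $T$-line and let the points come together.
Let $V\subset L$ be as in Lemma \ref{reduction}; note that $V$ is perfect.
The subfield $k_0(t+u)\subset L$ lies in $V$, hence so does its algebraic closure in $L$.
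The latter maps isomorphically onto the residue field $\Omega$. Thus the residue map $V\ra\Omega$ has two sections over $k_0$,
namely the inclusion $\iota$, and a section $\iota'$ with $\iota'(t)=t+u$.

In the ring $\Lambda(V)[T]$, put $s=T-[t]$, $s'=T-[t+u]$ and $P=s^j(s')^{j'}$. For $A=V$ and $A=L$ define
$$
E(A)=\bigl(\Lambda(A)[T]/(\pi^b,P^d)\bigr)^N.
$$
Using the powers of $s$ as a basis, we identify $E(A)$ with $A^n$, where $n=bd(j+j')N$.
Both $s$ and $s'$ reduce to $s\in\Lambda(\Omega)[s]$, so reduction of coordinates is the natural map $E(V)\ra J_{j+j'}$.
On the other hand, $s-s'$ is a unit in $\Lambda(L)$. The Chinese Remainder Theorem gives a bijection
$$
E(L)\lra\bigl(\Lambda(L)[s]/(\pi^b,s^{dj})\bigr)^N\times\bigl(\Lambda(L)[s']/(\pi^b,(s')^{dj'})\bigr)^N.
$$
It is given by an invertible matrix over $\Lambda(L)/\pi^b$, whence is an $L^\times$-equivariant isomorphism of varieties.
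Regard the first factor as the base change of $J_j$ along $\iota$, and the second as the base change of $J_{j'}$ along $\iota'$,
with $s$ renamed $s'$. Let $Y\subset E(L)$ be the product of the resulting base changes of $C$ and $C'$.
It is irreducible and $L^\times$-stable, contains the origin, and has codimension $\codim(C)+\codim(C')$.
Choose an irreducible component $D$ of its reduction $\overline{Y}\subset J_{j+j'}$. Then $D$ is $\Omega^\times$-stable, and has the desired codimension
by Lemma \ref{reduction}.

Now let $\bar{x}\in D$. It is the reduction of a point of $Y\cap E(V)$, which we represent by a vector $x$ over $\Lambda(V)[T]$.
The homomorphism $\Lambda(\Omega)[s]\ra\Lambda(L)[s']$ given by $\iota'$ and $s\mapsto s'$ sends
$T=s+[t]$ to $s'+[t+u]=T$. So it fixes the coefficients of $f$, and the same is obviously true for $\iota$.
Consequently $f_\mu(x)$ lies in both $(\pi^{b_\mu},s^{d_\mu j})$ and $(\pi^{b_\mu},(s')^{d_\mu j'})$,
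hence in the ideal $(\pi^{b_\mu},P^{d_\mu})$ of $\Lambda(L)[T]$.
Its remainder under division by the monic polynomial $P^{d_\mu}$ thus has coefficients in
$\pi^{b_\mu}\Lambda(L)\cap\Lambda(V)=\pi^{b_\mu}\Lambda(V)$. Since $P$ reduces to $s^{j+j'}$, we get $\bar{x}\in Z_{j+j'}$.

Finally, expand $x$ in powers of $s'$. The coordinates of the first $dj'$ coefficients lie in $V$, and they satisfy the equations
for $C'$ with $\iota'$ applied to the coefficients. As $\iota'$ is a section of the residue map, the truncation of $\bar{x}$ lies in $C'$.
The same argument with $s$ and $\iota$ shows that $D$ refines $C$.
\qed

\medskip
In particular, $\gamma_{j+j'}\leq\gamma_j+\gamma_{j'}$. By Fekete's Lemma on subadditive sequences,
$$
\lambda=\lim_{j\ra\infty}\gamma_j/j=\inf_{j\geq 1}\gamma_j/j
$$
exists, and $\lambda\leq aN-1$ by (\ref{krull}). We define the \emph{excess} of a cone $C$ of level $j$ as
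$$
\exc(C)=\codim(C)-\lambda j\geq 0.
$$
In Proposition \ref{collision} we then have $\exc(D)=\exc(C)+\exc(C')$.
The second estimate says that a cone of small excess contains jets that are not too divisible:

\begin{proposition}
\label{base points}
Let $C$ be a cone of level $j$, and $0\leq n\leq j$. If $x\equiv 0$ modulo $(\pi^a,s^n)$ for all $x\in C$, then $\exc(C)\geq n$.
\end{proposition}

\proof
Let $C_0\subset C$ be the locus where $x\equiv 0$ modulo $s^n$. It contains the origin, and by assumption it is cut out in $C$
by $(b-a)nN$ coordinates. Hence
$$
\dim(C_0)\geq bdjN-\codim(C)-(b-a)nN.
$$
The points of $C_0$ take the form $x=s^nz$, where $z$ belongs to the affine space $(\Lambda(\Omega)[s]/(\pi^b,s^{dj-n}))^N$.
Since $f_\mu(x)=s^{d_\mu n}f_\mu(z)$ and $dj-n\geq d(j-n)$, the point $z$ truncates to a point of $Z_{j-n}$. Therefore
$$
\dim(C_0)\leq b(dj-n)N-\gamma_{j-n}.
$$
Together these give $\codim(C)\geq\gamma_{j-n}+aNn\geq\lambda j+(aN-\lambda)n\geq\lambda j+n$.
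\qed

\section{An invariant valuation}
\label{valuation}

We keep the notation of Section \ref{cones}. Let $G=\Aut(\Omega/k)$, and let $S$ be the strict henselization of $R$
with respect to the separable closure $k^s\subset\Omega$.
A polynomial in $\Lambda(k_0)[T]$ not divisible by $\pi$ is a unit in $\Lambda(\Omega)[[s]]$,
so we have a local homomorphism $R\ra\Lambda(\Omega)[[s]]$. The target is strictly henselian, hence there is a unique local extension
$$
S\lra\Lambda(\Omega)[[s]]
$$
inducing $k^s\subset\Omega$. By uniqueness it is $G$-equivariant, where $G$ acts on the coefficients of power series.
We use it to evaluate polynomials $g\in S[X]$ on jets.

Fix a nonprincipal ultrafilter $\shU$ on the positive integers.
A sequence of cones $\bC=(C_\nu)_{\nu\geq 1}$ is called \emph{extremal} if $C_\nu$ has level at least $\nu$ and $\exc(C_\nu)/\nu\ra 0$.
For example, one may take for $C_\nu$ a component of $Z_\nu$ of maximal dimension.
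By Proposition \ref{collision}, any two extremal sequences are refined termwise by a third.

We say that an extremal sequence is \emph{divisible by $\pi^e$} if there is some $0<\delta\leq 1$ so that, for almost all $\nu$,
$$
x\equiv 0\text{ modulo }(\pi^e,s^{\lfloor\delta\nu\rfloor})\quad\text{for all }x\in C_\nu.
$$
This always holds for $e=0$, and by Proposition \ref{base points} it never holds for $e\geq a$.
Let $h<a$ be the largest exponent that occurs, and call an extremal sequence \emph{deep} if it is divisible by $\pi^h$.
Extremal refinements of deep sequences are deep, so finitely many deep sequences have a common deep refinement.

Let $\bC$ be deep, $\delta>0$ be sufficiently small, and $n=\lfloor\delta\nu\rfloor$.
For almost all $\nu$, each $x\in C_\nu$ can be written as $x\equiv\pi^hy$ modulo $s^n$.
Since $b-h\geq c$, the vector $y$ is well-defined modulo $(\pi^c,s^n)$. For $g\in S[X]$ and $0\leq e\leq c$, consider the condition
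\begin{equation}
\label{condition}
g(y)\equiv 0\text{ modulo }(\pi^e,s^n).
\end{equation}
It defines a closed subset of $C_\nu$, because the coordinates of $y$, or their $p^h$-th powers, are coordinates of $x$.
Let $w_\bC(g)$ be the largest $e\in\{0,\ldots,c\}$ so that, for some $\delta>0$ and almost all $\nu$, condition (\ref{condition}) holds on all of $C_\nu$.
The same is then true for every smaller $\delta$.

\begin{lemma}
\label{truncated valuation}
The function $w=w_\bC$ has the following properties, for $g,g'\in S[X]$:
\begin{enumerate}
\item $w(g+g')\geq\min\{w(g),w(g')\}$.
\item $w(gg')=\min\{c,w(g)+w(g')\}$.
\item $w(1)=0$, $w(\pi)=1$, and $w(0)=w(f_1)=\ldots=w(f_m)=c$.
\item $\min\{w(X_1),\ldots,w(X_N)\}=0$.
\item $w(g^p-T(g')^p)=\min\{c,pw(g),pw(g')\}$.
\end{enumerate}
\end{lemma}

\proof
Assertion (i), the values at $1,\pi,0$, and the inequalities $\geq$ in (ii) and (v) are immediate.
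Lift $y$ to the $\pi$-torsion free ring $\Lambda(\Omega)[s]/(s^n)$. Then $\pi^{hd_\mu}f_\mu(y)$ is divisible by $\pi^{b_\mu}$,
and $b_\mu-hd_\mu\geq c$. This shows $w(f_\mu)=c$.
If (iv) fails, then $\bC$ is divisible by $\pi^{h+1}$, which contradicts the choice of $h$.

It remains to prove the inequalities $\leq$ in (ii) and (v). Put $e=w(g)$ and $e'=w(g')$.
Take any sufficiently small $\delta>0$, and set $n=\lfloor\delta\nu\rfloor$ and $n'=\lfloor\delta\nu/p\rfloor$, so that $2n'\leq pn'\leq n$.

In (ii) we may assume $e+e'<c$. For almost all $\nu$, the congruences $g(y)\equiv 0$ modulo $(\pi^{e+1},s^{n'})$ and
$g'(y)\equiv 0$ modulo $(\pi^{e'+1},s^{n'})$ define proper closed subsets of $C_\nu$.
Since $C_\nu$ is irreducible, there is a point outside both. At this point we have
$$
g(y)\equiv\pi^ev,\qquad g'(y)\equiv\pi^{e'}v'\qquad\text{modulo }(\pi^c,s^n),
$$
where $v,v'\in\Lambda(\Omega)[[s]]$ have reductions $\bar{v},\bar{v}'\in\Omega[[s]]$ of order less than $n'$.
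Then $\bar{v}\bar{v}'$ has order less than $n$, so $g(y)g'(y)$ is nonzero modulo $(\pi^{e+e'+1},s^n)$.
As $\delta$ was arbitrarily small, $w(gg')\leq e+e'$.

In (v), put $e_0=\min\{e,e'\}$ and assume $pe_0<c$. For almost all $\nu$ there is a point of $C_\nu$ at which
$g(y)\equiv\pi^{e_0}v$ and $g'(y)\equiv\pi^{e_0}v'$ modulo $(\pi^c,s^n)$, where at least one of $\bar{v},\bar{v}'$ has order less than $n'$.
The reduction of $v^p-T(v')^p$ modulo $\pi$ is
$$
\bar{v}^p-(t+s)(\bar{v}')^p=(\bar{v}-t^{1/p}\bar{v}')^p-s(\bar{v}')^p.
$$
The two series on the right have no monomial in common, and one of $\bar{v}-t^{1/p}\bar{v}'$ and $\bar{v}'$ has order less than $n'$.
So the difference has order at most $p(n'-1)+1<n$. As before, $w(g^p-T(g')^p)\leq pe_0$.
\qed

\begin{proposition}
\label{invariant}
There is a $G$-invariant function $w_c:S[X]\ra\{0,\ldots,c\}$ with the five properties of Lemma \ref{truncated valuation}.
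\end{proposition}

\proof
Define $w_c(g)$ as the maximum of $w_\bC(g)$ over all deep sequences $\bC$.
If $\bD$ refines $\bC$, then $w_\bD\geq w_\bC$, because (\ref{condition}) depends only on $x$ modulo $s^n$, and $n\leq\nu$.
So on any finite set of polynomials, $w_c$ coincides with a single $w_\bC$. Each of the five properties involves only finitely many
polynomials at a time, and therefore holds for $w_c$.

An element $\sigma\in G$ acts on $J_j$ as a homeomorphism for the Zariski topology, and it fixes the coefficients of $f$.
It thus permutes the cones of each level, preserving codimension and divisibility, and so it permutes the deep sequences.
Since $S\ra\Lambda(\Omega)[[s]]$ is equivariant, $w_{\sigma\bC}(\sigma g)=w_\bC(g)$. Hence $w_c$ is invariant.
\qed

\begin{theorem}
\label{gauss}
For every perfect field $k_0$ of characteristic $p$, the discrete valuation ring $R=\Lambda(k_0)[T]_{(\pi)}$ is weakly $C_2$.
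\end{theorem}

\proof
Let $f$ be a system over $R$ with $N>\sum d_\mu^2$. After clearing denominators, Proposition \ref{invariant} applies for each $c\geq 1$.
Let $w(g)$ be the limit of the sequence $(w_c(g))_{c\geq 1}$ along $\shU$ in the compact space $\NN\cup\{\infty\}$.
Sum and minimum are continuous on this space, so $w$ is $G$-invariant and has the five properties with $c$ replaced by $\infty$.

It follows that $\mathfrak{p}=w^{-1}(\infty)$ is a prime ideal containing the $f_\mu$, and that $w$ defines a discrete valuation on the
fraction field of $S[X]/\mathfrak{p}$. Its valuation ring $R''$ has uniformizer $\pi$, dominates $S$, and carries an action of $G$.
The ring of invariants $R'=(R'')^G$ is the valuation ring of the fixed field. So it is a discrete valuation ring with uniformizer $\pi$.
It contains $R$ and the classes of the $X_i$, and these form a primitive zero of $f$ by (iii) and (iv).

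Let $k'\subset k''$ be the residue fields. The inclusion $k^s\subset k''$ is $G$-equivariant and $G$ acts trivially on $k'$, whence $k'\cap k^s=k$.
Suppose $t$ were a $p$-th power in $k''$. Then there would be $g,g'\in S[X]$ with $w(g)=w(g')<\infty$ and $w(g^p-T(g')^p)>pw(g')$, contradicting (v).
Since $t$ is a $p$-basis of $k$, the extension $k\subset k'$ is separable. Altogether it is regular.
\qed

\section{Arbitrary residue fields}
\label{arbitrary}

A field with a finite $p$-basis may well have infinite transcendence degree over each of its perfect subfields,
so Proposition \ref{permanence} alone does not reach all residue fields.
We bridge the gap by Taylor expansion and Artin approximation, the latter expressed with ultraproducts in the manner of \cite{Becker et al 1979}.

\begin{theorem}
\label{main}
Let $R$ be a discrete valuation ring whose residue field $k$ has characteristic $p$, and suppose $[k:k^p]\leq p^r$ with $r\geq 1$.
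Then $R$ is weakly $C_{r+1}$.
\end{theorem}

\proof
By Proposition \ref{permanence} (i), we may pass to Gauss extensions and complete. So we assume that $R$ is complete and $[k:k^p]=p^r$.
In mixed characteristic, $R$ contains a complete discrete valuation ring with uniformizer $p$ and residue field $k$
(\cite{Matsumura 1986}, Section 29), and by Proposition \ref{permanence} (ii) it suffices to treat this subring.
Thus, for the appropriate choice of $\Lambda$, we may assume in all cases that $R$ is a $\Lambda(\FF_p)$-algebra with uniformizer $\pi$.

Let $k_0$ be the perfect closure of $k$, and $H$ be the henselization of the polynomial ring $\Lambda(k_0)[\tau_1,\ldots,\tau_r]$ at the
ideal $(\pi,\tau_1,\ldots,\tau_r)$. Then $H/\pi H$ is a regular local ring, whose fraction field $F$ is separable algebraic over $k_0(\tau_1,\ldots,\tau_r)$.
The ring $\Lambda(k_0)[\tau_1,\ldots,\tau_r]_{(\pi)}$ is weakly $C_{r+1}$, by Theorem \ref{gauss} and Proposition \ref{permanence} (iv).
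The discrete valuation ring $H_{(\pi)}$ is a filtered union of extensions of it with finite residue degree.
By Proposition \ref{permanence} (ii) and (iii), it is weakly $C_{r+1}$ as well.

Next, we map $R$ to the completion $\widehat{H}=\Lambda(k_0)[[\tau_1,\ldots,\tau_r]]$.
Choose $T_1,\ldots,T_r\in R$ lifting a $p$-basis $t_1,\ldots,t_r$ of $k$. The $t_i$ are algebraically independent over $\FF_p$, and $k$ is separable
over $\FF_p(t_1,\ldots,t_r)$. Hence $R$ is formally smooth over $A=\Lambda(\FF_p)[T_1,\ldots,T_r]_{(\pi)}$ for the $\pi$-adic topology
(\cite{Matsumura 1986}, Theorems 26.9 and 28.10). Make $\widehat{H}$ an $A$-algebra via $T_i\mapsto[t_i]+\tau_i$.
Then the composite $R\ra k\subset k_0$ lifts to a homomorphism of $A$-algebras $R\ra\widehat{H}$.

According to \cite{Artin 1969}, Theorem 1.10, a finite set of polynomial equations over $H$ that is solvable in $\widehat{H}$ is solvable in $H$.
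So each finitely generated $H$-subalgebra $B_\alpha\subset\widehat{H}$ admits an $H$-homomorphism to $H$.
Choose an ultrafilter $\shU$ on the set of indices that contains all the sets $\{\beta\mid B_\alpha\subset B_\beta\}$.
These homomorphisms combine to an $H$-homomorphism from $\widehat{H}$ to the ultrapower $H^\shU$. Consider the composite
$$
\varphi:R\lra\widehat{H}\lra H^\shU.
$$
The maximal ideal of $\widehat{H}$ is generated by that of $H$. Therefore the composite of $\varphi$ with the residue map $H^\shU\ra k_0^\shU$
is the canonical map $R\ra k\subset k_0\subset k_0^\shU$.

Now let $f$ be a system over $R$ with $N>\sum d_\mu^{r+1}$. Then $\varphi(f)$ is represented by systems $f^{(\alpha)}$ over $H$ of the same degrees.
Each has a primitive zero in some admissible extension $H_{(\pi)}\subset R_\alpha$, say with residue field $k_\alpha$.
Put $R'=(\prod_\shU R_\alpha)^\natural$. Via $\varphi$, this is an extension of $R$ with uniformizer $\pi$, in which $f$ has a primitive zero.
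We have to check that its residue field $k'=\prod_\shU k_\alpha$ is regular over $k$.

The $p$-basis $t_i$ of $k$ is sent to the elements $t_i+\tau_i$, which form a $p$-basis of $F$ because $k_0$ is perfect.
They remain $p$-independent in each $k_\alpha$, hence in $k'$. So $k\subset k'$ is separable.
Let $z=(z_\alpha)\in k'$ be algebraic over $k$, with minimal polynomial $q$. The image of $q$ under $\varphi$ is represented by
monic polynomials over $H/\pi H$, so almost all $z_\alpha$ are integral over this ring. They lie in $F$ because $F\subset k_\alpha$ is regular,
and then in $H/\pi H$ by normality. Passing to the residue field of $H$, we see that $q$ has a root in $k_0^\shU$, hence in $k_0$.
Thus $z$ is purely inseparable over $k$, and separability gives $z\in k$.
\qed

\medskip
The usual normic forms show that the number of variables cannot be lowered:

\begin{proposition}
\label{sharp}
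Let $R$ be a discrete valuation ring with residue field $k$ of characteristic $p$, and $r\geq 1$.
Suppose that $[k:k^p]\geq p^r$, or that $r=1$ and $k$ is not algebraically closed.
Then there is a form over $R$ of some degree $d\geq 2$ in $d^{r+1}$ variables that has no nontrivial zero in any admissible extension.
\end{proposition}

\proof
In the first case, choose $p$-independent elements $t_1,\ldots,t_r\in k$ and take the form $\sum_I t^IX_I^p$, where $I$ runs through $\{0,\ldots,p-1\}^r$.
In the second case, take the norm form of a nontrivial finite extension of $k$.
Either way we have a form of degree $d\geq 2$ in $d^r$ variables that stays anisotropic over all regular extensions of $k$.
Lift it to a form $g$ over $R$, and consider $\sum_{i=0}^{d-1}\pi^ig(X^{(i)})$ in $d$ disjoint sets of variables, where $\pi$ is a uniformizer.
Over an admissible extension, the $i$-th summand has finite valuation congruent to $i$ modulo $d$ whenever $X^{(i)}\neq 0$. So there is no cancellation.
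\qed

\section{Special fibers and rational points}
\label{applications}

In this final section, $R$ is a discrete valuation ring with uniformizer $\pi$, fraction field $K$, and residue field $k$ of characteristic $p$.
We assume $[k:k^p]\leq p^r$ with $r\geq 1$, and let $Y\subset\PP^n_K$ be the closed subscheme defined by forms of degrees $d_1,\ldots,d_m$ with
$$
d_1^{r+1}+\ldots+d_m^{r+1}\leq n.
$$
By Theorem \ref{main}, there is an admissible extension $R\subset R'$, with fraction field $K'$ and residue field $k'$, so that $Y(K')$ is nonempty.

\begin{theorem}
\label{split}
Let $\shX$ be a regular proper flat $R$-scheme admitting a $K$-morphism $Y\ra\shX_K$. Then the special fiber $\shX_k$ is split.
\end{theorem}

\proof
By properness, $\shX'=\shX\otimes_RR'$ has a section over $R'$. Let $x'\in\shX'$ be the image of the closed point, and $x\in\shX_k$ the point below.
The local homomorphism $\shO_{\shX,x}\ra\shO_{\shX',x'}$ is flat. Its closed fiber is a localization of $\kappa(x)\otimes_kk'$, which is a regular ring
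because $k\subset k'$ is separable. Hence $\shO_{\shX',x'}$ is regular (\cite{Matsumura 1986}, Theorem 23.7).
The section maps this ring to $R'$ and sends $\pi$ to a uniformizer, so $\pi$ does not lie in the square of the maximal ideal.
Consequently the special fiber of $\shX'$ is regular at the rational point $x'$, hence smooth there. So $\shX_k$ is smooth at $x$.
The connected component of the smooth locus containing $x$ has a $k'$-valued point.
It is geometrically connected because $k$ is algebraically closed in $k'$, and thus geometrically integral.
\qed

\medskip
Without a regular model, one has the following substitute. Its assumption on $R$ holds if $R$ is complete or $K$ has characteristic zero.

\begin{proposition}
\label{smooth model}
Suppose $R$ is excellent. Then there is a smooth $R$-scheme $U$ of finite type with nonempty geometrically integral special fiber,
and a $K$-morphism $U_K\ra Y$.
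\end{proposition}

\proof
Let $K\subset K_1$ be finite and purely inseparable. The integral closure $R_1$ of $R$ in $K_1$ is a discrete valuation ring,
finite over $R$ by excellence. Lemma \ref{base change} shows that $K'\otimes_KK_1$ is a field. So $K\subset K'$ is separable.
Now $R\subset R'$ preserves uniformizers and is separable on both fraction fields and residue fields.
By N\'eron desingularization, $R'$ is then a filtered colimit of smooth $R$-algebras
(\cite{Artin 1969}, Section 4, or \cite{BLR 1990}, Section 3.6).
A primitive zero in $R'$ of the equations for $Y$ comes from a zero with an invertible entry in one of these algebras $B$.
The special fiber of $\Spec(B)$ has a $k'$-valued point, and the connected component containing it is geometrically integral.
Remove the other components to obtain $U$.
\qed

\begin{theorem}
\label{pac}
Suppose $R$ is henselian and excellent, and $k$ is PAC. Then $Y(K)$ is nonempty. In particular, $K$ is a $C_{r+1}$ field.
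\end{theorem}

\proof
The special fiber of $U$ in Proposition \ref{smooth model} has a rational point, which lifts to an $R$-valued point by Hensel's Lemma.
\qed

\medskip
Conversely, a discretely valued field with $[k:k^p]\geq p^{r+1}$ is not $C_{r+1}$, by Proposition \ref{sharp}.
This proves the third theorem of the introduction. Together with Proposition \ref{sharp} and Lang's theorem for algebraically closed residue fields,
we obtain the least $i$ for which a complete discretely valued field with PAC residue field $k$ of characteristic $p$ is $C_i$:
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c}
\text{residue field } k & \text{least } i\\
\hline
\text{algebraically closed} & 1\\
\hline
\text{perfect, not algebraically closed} & 2\\
\hline
{[k:k^p]}=p^r\text{ with }1\leq r<\infty & r+1\\
\hline
{[k:k^p]}=\infty & \text{none}
\end{array}
$$

\begin{remark}
\label{special cases}
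Two special cases with $r=1$ connect our results to older conjectures.
If $K$ is a $p$-adic field, the Lang--Weil estimates \cite{Lang; Weil 1954} applied to Proposition \ref{smooth model}
give points on $Y$ over all unramified extensions of large degree, hence a zero-cycle of degree one. This is the property $C_2^0$
of Kato and Kuzumaki \cite{Kato; Kuzumaki 1986}.
If $k$ is a perfect PAC field, Theorem \ref{pac} for $k((\pi))$ and the construction in Proposition \ref{sharp} show that $k$ is $C_1$,
as asked by Ax \cite{Ax 1968}. Neither statement is used in our arguments.
\end{remark}

\end{document}
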